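\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\ve{\varepsilon}
\def\bx{\mathbf x}
\def\bb{\mathbf b}
\def\bq{\mathbf q}
\def\suma{\sideset{}{^*}\sum_{a\bmod q}}

\numberwithin{equation}{section}

\begin{document}

\title[Divisors of a quadratic form]
{The error term for the sum of divisors of a ternary quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Define $E(X)$ by
$$\sum_{1\le m_1,m_2,m_3\le X}\tau(m_1^2+m_2^2+m_3^2)=C_1X^3\log X+C_2X^3+E(X).$$
Zhao proved that $E(X)\ll X^2\log^7X$. We show that
$$E(X)\ll X^2(\log X)^{8/5+\ve},\qquad E(X)=\Omega_\pm(X^2\log X\log\log X),$$
and we evaluate $E(X)$ to within $O(X^{11/6+\ve})$. The proof of the upper bound also lowers Walfisz's exponent $2/3$, in the error term $O(x\log^{2/3}x)$ for $\sum_{n\le x}\sigma(n)$, to $3/5+\ve$.
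\end{abstract}

\maketitle

\section{Introduction}

Write $\tau$ for the divisor function, and put
$$S_k(X)=\sum_{1\le m_1,\dots,m_k\le X}\tau(m_1^2+\dots+m_k^2).$$
An asymptotic formula for $S_2(X)$ with error $O(X^{5/3}\log^9X)$ is due to Gafurov \cite{Ga}, and Yu \cite{Yu} reduced the error to $O(X^{3/2+\ve})$. In three variables, we write
\begin{equation}\label{e11}
S_3(X)=C_1X^3\log X+C_2X^3+E(X),\qquad C_1=\frac{8\zeta(3)}{5\zeta(4)},
\end{equation}
with $C_2$ as in \eqref{C2} below. (In \cite{Z} the constant $C_1$ is misprinted with $\zeta(5)$.) Calder\'on and de Velasco \cite{CV} found the leading term, Guo and Zhai \cite{GZ} showed that $E(X)\ll X^{8/3+\ve}$, and Zhao \cite{Z} proved
$$E(X)\ll X^2\log^7X.$$
Later papers, such as \cite{LZ,SZ}, treat other forms and other divisor functions. To our knowledge Zhao's bound has not been improved. Zhao also observed that $E(X)\ne o(X^2\log X)$, which raises the question whether $E(X)\ll X^2\log X$. Our main result sharpens Zhao's bound, and shows that this estimate holds in mean square but not pointwise.

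\begin{thm}\label{t1}
For every $\ve>0$ we have
\begin{equation}\label{upper}
E(X)\ll_\ve X^2(\log X)^{8/5+\ve}.
\end{equation}
Moreover,
\begin{equation}\label{omega}
E(X)=\Omega_\pm(X^2\log X\log\log X)
\end{equation}
and
\begin{equation}\label{mean}
\frac1X\int_X^{2X}E(t)^2\,dt\ll (X^2\log X)^2.
\end{equation}
\end{thm}

All three statements come from an explicit formula. Let $\psi(t)=t-\lfloor t\rfloor-\frac12$, and let $\chi_4$ be the non-principal character modulo $4$. In a sum over $r$ we always write $r=uv^2$ with $u$ square-free.

\begin{thm}\label{t2}
There are constants $C_3,C_4,C_5$ such that
\begin{align*}
E(X)=&-\frac{9X^2}{2L(2,\chi_4)}\sum_{r=1}^\infty\frac{\chi_4(u)}{r}
\Big(\log\frac Xr+C_3\Big)\psi\Big(\frac X{uv}\Big)\\
&+C_4X^2\log X+C_5X^2+O_\ve(X^{11/6+\ve}).
\end{align*}
\end{thm}

This links $E(X)$ to the classical formula
$$\sum_{n\le x}\sigma(n)=\frac{\pi^2}{12}x^2-x\sum_{n\le x}\frac1n\psi\Big(\frac xn\Big)+O(x),$$
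where $\sigma(n)=\sum_{d\mid n}d$. Walfisz \cite{W} proved in 1963 that the sum on the right is $O(\log^{2/3}x)$, and this has remained the best bound (see \cite{BD}). We improve the exponent.

\begin{thm}\label{t3}
Let $\chi$ be a fixed Dirichlet character. For $1\le N\le x$,
$$\sum_{n\le N}\frac{\chi(n)}n\psi\Big(\frac xn\Big)\ll_{\chi,\ve}(\log 2x)^{3/5+\ve}.$$
In particular, $\sum_{n\le x}\sigma(n)=\frac{\pi^2}{12}x^2+O_\ve\big(x(\log 2x)^{3/5+\ve}\big)$.
\end{thm}

We expect \eqref{omega} to give the maximal order of $E(X)$. We have not proved this: a gap of about $(\log X)^{3/5}$ remains between \eqref{upper} and \eqref{omega}.

Theorem \ref{t2} is proved in Sections 3 and 4, and Theorem \ref{t3} in Sections 5--7. The second proof starts from Karatsuba's method of sums of reciprocals of primes \cite{Ka}, whose real analogue is due to Bourgain and Garaev \cite{BG}. Like Vinogradov's method, it stops at the exponent $2/3$. Beyond that point we show that a large exponential sum forces the sums of reciprocals to have additive structure, in the spirit of \cite{BGK,BKT}, and we then rule this structure out.

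Apart from standard results, we use one theorem from a recent preprint, namely Raghavan's bound \cite{R} in the Freiman--Ruzsa theorem. It is stated as Lemma \ref{rag}, and is needed only for Theorem \ref{t3} and \eqref{upper}. Without it, our argument gives \eqref{upper} with $5/3$ in place of $8/5$.

\section{Preliminaries}

We take $X$ to be large, and write $e(z)=e^{2\pi iz}$. The small positive number $\ve$ may change from line to line. A star restricts a sum to reduced residues, $c_q(n)$ is Ramanujan's sum, and $|\bx|$ is the Euclidean norm.

Fix a smooth real function $\omega$ on $(0,\infty)$ with $\omega(t)+\omega(1/t)=1$ and $\omega(t)=0$ for $t\ge2$. Its Mellin transform $\widetilde\omega(s)$ continues to an odd function which decays rapidly in vertical strips. The only pole is a simple one at $0$, with residue $1$. Put
\begin{equation}\label{V}
V(t)=2\sum_{k\ge1}\frac{\omega(k/t)}k=\frac1{2\pi i}\int_{(2)}\Phi(s)t^s\,ds,\qquad
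\Phi(s)=2\widetilde\omega(s)\zeta(1+s).
\end{equation}
Near $0$ we have $\Phi(s)=2s^{-2}+2\gamma s^{-1}+O(1)$. Also
\begin{equation}\label{Vb}
V(t)=0\ \ (t\le\tfrac12),\qquad V(t)\ll\log(2+t),\qquad t^jV^{(j)}(t)\ll_j1\ \ (j\ge1).
\end{equation}
The indicator of $d\mid n$ is $d^{-1}\sum_{q\mid d}c_q(n)$, and therefore
\begin{equation}\label{tau}
\tau(n)=2\sum_{d\mid n}\omega\Big(\frac d{\sqrt n}\Big)=\sum_{q\ge1}\frac{c_q(n)}qV\Big(\frac{\sqrt n}q\Big).
\end{equation}

We recall three standard estimates. By Vaaler's theorem \cite[Theorem A.6]{GK}, for $H\ge1$ there are $a_h\ll1/|h|$ and $b_h\ll1/H$ such that, for all real $t$,
\begin{equation}\label{vaaler}
\Big|\psi(t)-\sum_{0<|h|\le H}a_he(ht)\Big|\le\sum_{|h|\le H}b_he(ht).
\end{equation}
Let $\chi$ be a fixed character and $2\le M<M'\le2M$. After splitting into residue classes, \eqref{vaaler} and the second derivative test give van der Corput's bound
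\begin{equation}\label{vdc}
\sum_{M<n\le M'}\chi(n)\psi(x/n)\ll x^{1/3}+M^{3/2}x^{-1/2}.
\end{equation}
Vinogradov's method \cite[Theorem 8.25]{IK} gives, for some $c>0$,
\begin{equation}\label{vin}
\sum_{M<n\le M'}\chi(n)e(y/n)\ll M\exp\Big(-c\,\frac{\log^3M}{\log^2y}\Big)\qquad(M\le y^{1/3}).
\end{equation}

\begin{lemma}\label{l21}
Fix $\frac12<\theta\le1$. For $0\le x\le X$ and $Y\ge1$,
$$\sum_{r\le Y}\chi_4(u)\psi\Big(\frac x{uv}\Big)\ll X^{(1-\theta)/2}Y^\theta.$$
\end{lemma}

\begin{proof}
Since $\mu^2(u)=\sum_{d^2\mid u}\mu(d)$, we have for every $z$
\begin{equation}\label{mob}
\sum_{r\le Y}\frac{\chi_4(u)}{r^z}\psi\Big(\frac x{uv}\Big)
=\sum_{\substack{d,v\ge1\\ d\ \mathrm{odd}}}\frac{\mu(d)}{(dv)^{2z}}
\sum_{n\le Y/(dv)^2}\frac{\chi_4(n)}{n^z}\psi\Big(\frac x{d^2vn}\Big).
\end{equation}
Take $z=0$. As a function of $n\ge X^{1/2}$, the last factor has total variation $O(X^{1/2})$. So the inner sum is
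$$\ll\min\big(Y(dv)^{-2},X^{1/2}\big)\le X^{(1-\theta)/2}Y^\theta(dv)^{-2\theta}.\qedhere$$
\end{proof}

\section{Estimates involving the Gauss sum}

For $(a,q)=1$ let
$$S(q,a,b)=\sum_{m=1}^qe\Big(\frac{am^2+bm}q\Big),\qquad S(q,a)=S(q,a,0).$$
We use the following classical facts (compare \cite[Section 3]{Z}). We have $|S(q,a,b)|\le(2q)^{1/2}$, and for $(q_1,q_2)=1$,
\begin{equation}\label{g1}
S(q_1q_2,a_1q_2+a_2q_1,b)=S(q_1,a_1q_2^2,b)S(q_2,a_2q_1^2,b).
\end{equation}
For odd $q$,
\begin{equation}\label{g2}
S(q,a,b)=e\Big(-\frac{\overline{4a}\,b^2}q\Big)\Big(\frac aq\Big)S(q,1),\qquad S(q,1)^2=\chi_4(q)q.
\end{equation}
Next, $S(2,a)=0$. For $j\ge2$, the sum $S(2^j,a,b)$ vanishes when $b$ is odd, and equals $e(-\overline a(b/2)^2/2^j)S(2^j,a)$ when $b$ is even. Here
\begin{equation}\label{g3}
S(2^j,a)=\begin{cases}(1+i^a)2^{j/2},&j\text{ even},\\ e(a/8)2^{(j+1)/2},&j\text{ odd},\end{cases}
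\qquad S(2^j,a)^2=2^{j+1}e(a/4).
\end{equation}
For $\bb\in\Z^3$ put
$$T(q;\bb)=\suma S(q,a,b_1)S(q,a,b_2)S(q,a,b_3).$$
This is multiplicative in $q$ and is $O(q^{5/2})$. If $p\nmid2|\bb|^2$, then \eqref{g2} gives
\begin{equation}\label{Tp}
T(p;\bb)=p^2\Big(\frac{-|\bb|^2}p\Big),\qquad T(p^j;\bb)=0\quad(j\ge2).
\end{equation}
To exploit the oscillation in \eqref{Tp} we use a differencing argument of the kind found in Heath-Brown \cite{HB}.

\begin{lemma}\label{l31}
Let $\xi$ be a primitive real character of conductor $f>1$. For $M\ge1$ and real $Y$,
$$\sum_{m\le M}\xi(m)e(Y/m)\ll(fM)^\ve\big(|Y|^{1/2}+M^{1/2}f^{1/4}\big).$$
\end{lemma}

\begin{proof}
It is enough to treat the sum $\Sigma$ over a subinterval of $(M/2,M]$. Put $Z=1+|Y|/M$. The P\'olya--Vinogradov inequality and partial summation give $\Sigma\ll f^{1/2+\ve}Z$.

The odd part $g$ of $f$ is square-free, and $g\ge f/8$. Apart from a possible restriction to odd $m$, we have $\xi(m)\xi(m+8h)=\big(\frac{m(m+8h)}g\big)$. For $p\nmid2h$, the sum $\sum_{m\bmod p}\big(\frac{m(m+8h)}p\big)e(am/p)$ equals $-1$ if $p\mid a$. Otherwise it has modulus at most $2\sqrt p$, by Weil's bound. By completion, the sum of $\xi(m)\xi(m+8h)$ over an interval of length at most $M$ is thus
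$$\ll f^\ve(h,g)(f^{1/2}+M/f).$$
For $1\le h\le M/Z$, the function $Y/(m+8h)-Y/m$ has variation $O(1)$ on $(M/2,M]$. Van der Corput's inequality with these shifts $8h$ therefore gives
$$|\Sigma|^2\ll MZ+f^\ve(Mf^{1/2}+M^2/f),$$
and this is trivial if $M/Z<1$. The lemma follows from our two bounds, because $\min(f^{1/2}Z,Mf^{-1/2})\le(MZ)^{1/2}$.
\end{proof}

Define the right-continuous function
$$\Psi_{a,q}(x)=-\sum_{m=1}^qe\Big(\frac{am^2}q\Big)\psi\Big(\frac{x-m}q\Big).$$
If $\delta_m$ is the unit mass at $m$, then
\begin{equation}\label{meas}
\sum_{m\in\Z}e\Big(\frac{am^2}q\Big)\delta_m=\frac{S(q,a)}q\,dx+d\Psi_{a,q}(x).
\end{equation}
For $I\subseteq\{1,2,3\}$ let
$$\Theta_I(q,\bx)=q^{-2}\suma S(q,a)^{3-|I|}\prod_{j\in I}\Psi_{a,q}(x_j).$$

\begin{lemma}\label{l32}
If $|I|\ge2$, $Q\le4X$ and $\bx\in[0,X]^3$, then
$$\sum_{q\le Q}\Theta_I(q,\bx)\ll X^{5/6+\ve}.$$
\end{lemma}

\begin{proof}
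Put $x'=\lfloor x\rfloor+\frac12$. Between integers $\Psi_{a,q}$ has slope $O(q^{-1/2})$, and each $(x'-m)/q$ is at distance at least $1/(2q)$ from $\Z$. Truncating the Fourier series of $\psi$, we get
$$\Psi_{a,q}(x)=\sum_{0<|b|\le X^3}\frac{S(q,a,b)}{2\pi ib}e\Big(\frac{bx'}q\Big)+O(q^{-1/2}).$$
Up to $O(X^{1/2+\ve})$, the sum in the lemma is therefore
\begin{equation}\label{dual}
\sum_{\bb}\prod_{j\in I}\frac1{2\pi ib_j}\sum_{q\le Q}\frac{T(q;\bb)}{q^2}e\Big(\frac{\bb\cdot\bx'}q\Big),
\end{equation}
where $0<|b_j|\le X^3$ for $j\in I$ and $b_j=0$ otherwise. Let $B=X^{2/3}$.

First take $\bb$ with all $|b_j|\le B$, and put $n=|\bb|^2$. Let $\xi$ be the primitive character attached to $\mathbb Q(\sqrt{-n})$. Its conductor is at most $4n$. Write $q^{-2}T(q;\bb)$ as a Dirichlet convolution $(\xi*\kappa)(q)$. By \eqref{Tp}, the Euler factor of $\kappa$ at $p\nmid2n$ is $1-p^{-2s}$, while $\kappa(p^j)\ll p^{j/2}$ for $p\mid2n$. Hence $\sum_d|\kappa(d)|d^{-1/2-\ve}\ll n^\ve$. By Lemma \ref{l31}, the sum over $q$ in \eqref{dual} is
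$$\ll X^\ve\sum_{d\le Q}|\kappa(d)|(BX/d)^{1/2}\ll X^{5/6+\ve}.$$
The sum over $\bb$ costs only a power of $\log X$.

We sort the remaining $\bb$ by the first index $j$ with $|b_j|>B$. After relabelling, this index is $1$. Fix $b_2,b_3$ and put $c=b_2^2+b_3^2$, which is non-zero since $|I|\ge2$. We have
$$T(q;\bb)=\sum_{m=1}^qe\Big(\frac{b_1m}q\Big)K(m),\quad
K(m)=\suma e\Big(\frac{am^2}q\Big)S(q,a,b_2)S(q,a,b_3).$$
By \eqref{g1}, $K(m)$ factors into sums of the same shape to prime power moduli $p^j$. For odd $p$, the factor is $\pm p^j$ times a Kloosterman sum in which $\overline a$ has coefficient $-\overline4c$. For $p=2$ and $j\ge2$, it is either zero or $2^{j+1}$ times a Kloosterman sum in which $\overline a$ has coefficient $-c/4$. Weil's bound gives $K(m)\ll q^{3/2+\ve}(q,c)^{1/2}$.

Summing geometric series, we deduce that the sum of $T(q;\bb)e(b_1x_1'/q)$ over $N$ consecutive values of $b_1$ is $\ll q^{3/2+\ve}(q,c)^{1/2}(N+q)$. By partial summation,
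$$\sum_{B<|b_1|\le X^3}\frac{T(q;\bb)}{b_1q^2}e\Big(\frac{b_1x_1'}q\Big)
\ll X^\ve(q,c)^{1/2}\big(q^{-1/2}+q^{1/2}B^{-1}\big).$$
Summing over $q$, $b_2$ and $b_3$, we find that these terms also contribute $O(X^{5/6+\ve})$ to \eqref{dual}.
\end{proof}

\section{The Proof of Theorem \ref{t2}}

By \eqref{tau} and \eqref{meas}, we have $S_3(X)=\sum_{I\subseteq\{1,2,3\}}R_I$, where
$$R_I=\sum_{q\ge1}\frac1q\suma\Big(\frac{S(q,a)}q\Big)^{3-|I|}
\int_{(0,X]^3}V\Big(\frac{|\bx|}q\Big)\prod_{j\in I}d\Psi_{a,q}(x_j)\prod_{j\notin I}dx_j.$$

\subsection*{The terms with $|I|\ge2$}
Integrate by parts in each $x_j$ with $j\in I$. We obtain $O(1)$ integrals of expressions
$$\pm\sum_q q^{|I|-2}\,\Theta_I(q,\bx)\Big(\prod_{j\in J}\frac\partial{\partial x_j}\Big)V\Big(\frac{|\bx|}q\Big),\qquad J\subseteq I.$$
Here $x_j\in\{0,X\}$ for $j\in I\setminus J$, and the other $k=3-|I|+|J|$ variables are integrated over $[0,X]$. Only $q\le2|\bx|\le4X$ contribute. By \eqref{Vb}, Lemma \ref{l32} and partial summation, the expression is $\ll X^{5/6+\ve}|\bx|^{1-k}$. Hence
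\begin{equation}\label{R2}
R_I\ll X^{11/6+\ve}\qquad(|I|\ge2).
\end{equation}

\subsection*{The term with $I=\emptyset$}
By \eqref{g2} and \eqref{g3}, $T(p^j;\mathbf0)=0$ for odd $j$. For even $j\ge2$ it equals $(1-1/p)p^{5j/2}$ if $p>2$, and $-2^{5j/2}$ if $p=2$. Thus
$$\mathcal Z(s):=\sum_{q\ge1}\frac{T(q;\mathbf0)}{q^{4+s}}
=\frac{1-2^{-2-2s}}{1-2^{-4-2s}}\cdot\frac{\zeta(3+2s)}{\zeta(4+2s)}.$$
The pole at $s=-1$ is cancelled, so $\mathcal Z$ is holomorphic and of polynomial growth in $\Re s\ge-5/4$. By \eqref{V},
$$R_\emptyset=\frac1{2\pi i}\int_{(2)}\Phi(s)\mathcal Z(s)X^{3+s}\int_{[0,1]^3}|\bx|^s\,d\bx\,ds.$$
Moving the line to $\Re s=-5/4$ gives
\begin{equation}\label{R0}
R_\emptyset=C_1X^3\log X+C_2X^3+O(X^{7/4}),
\end{equation}
where $C_1=2\mathcal Z(0)$ agrees with \eqref{e11}, and
\begin{equation}\label{C2}
C_2=2\mathcal Z'(0)+2\mathcal Z(0)\Big(\gamma+\int_{[0,1]^3}\log|\bx|\,d\bx\Big).
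\end{equation}

\subsection*{The terms with $|I|=1$}
These three terms are equal. Put
$$\Psi_q(x)=q^{-3}\suma S(q,a)^2\Psi_{a,q}(x).$$
Its jump at an integer $m\ge1$ is
$$A_q(m)=q^{-3}\suma S(q,a)^2e(am^2/q),$$
which is multiplicative in $q$. For odd $q$ we have $A_q(m)=\chi_4(q)c_q(m^2)q^{-2}$. Also $A_2(m)=0$, and $A_{2^j}(m)=2^{1-2j}c_{2^j}(m^2+2^{j-2})$ for $j\ge2$. The last quantity equals $-2^{-j}$ if $2^{j-2}\,\|\,m^2$, and vanishes otherwise. Comparing Euler factors, we find
$$\sum_{q\ge1}\frac{A_q(m)}{q^s}=\mathcal H(s)\sum_{\substack{r\ge1\\ uv\mid m}}\frac{\chi_4(u)}{r^{1+s}},\qquad
\mathcal H(s)=\frac{1-4^{-1-s}}{L(2+s,\chi_4)}.$$
A right-continuous periodic function with mean zero and constant slope between its jumps is determined by those jumps. Both $\Psi_q(x)$ and $-\psi(x/uv)$ are of this kind, and the latter jumps by $1$ at the multiples of $uv$. Comparing coefficients of $q^{-s}$, we conclude that
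$$\sum_{q\ge1}\frac{\Psi_q(x)}{q^s}=-\mathcal H(s)\mathcal D(s,x),\qquad
\mathcal D(s,x)=\sum_{r\ge1}\frac{\chi_4(u)}{r^{1+s}}\psi\Big(\frac x{uv}\Big).$$

Let $\phi_s(t)=\int_0^1\!\int_0^1(t^2+y^2+z^2)^{s/2}\,dy\,dz$. Integration by parts and \eqref{V} give
\begin{align*}
R_{\{1\}}=-\frac1{2\pi i}\int_{(2)}\Phi(s)\mathcal H(s)X^{2+s}
\Big(&\phi_s(1)\mathcal D(s,X)-\phi_s(0)\mathcal D(s,0)\\
&-\int_0^1\phi_s'(t)\mathcal D(s,tX)\,dt\Big)ds.
\end{align*}
By Lemma \ref{l21}, the series $\mathcal D(s,x)$ converges for $\Re s>-\frac12$. In the strip $-\frac12+\ve\le\Re s\le2$ it is $O((1+|s|)X^{1/4})$ for $0\le x\le X$, and $\phi_s,\phi_s'\ll1+|s|$ there. We move the line to $\Re s=-\frac12+\ve$, where the integral is $O(X^{7/4+\ve})$. It remains to find the contribution of the double pole at $0$.

The first term in the bracket gives
$$-2\mathcal H(0)X^2\sum_{r\ge1}\frac{\chi_4(u)}r\Big(\log\frac Xr+C_3\Big)\psi\Big(\frac X{uv}\Big)$$
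for a constant $C_3$. The second gives a fixed linear combination of $X^2\log X$ and $X^2$. For the third, let $|s|=\ve$ and split $\mathcal D$ at $r=Y=X^{5/6}$. The bound $\int_0^x\psi(t/uv)\,dt\ll r$ and Lemma \ref{l21} give
$$\int_0^x\mathcal D(s,t)\,dt\ll X^\ve\big(Y+X^{5/4}Y^{-1/2}\big)\ll X^{5/6+\ve}\qquad(0\le x\le X).$$
Since $\phi_s''(t)\ll t^{-1/2}$, integration by parts shows that the third term is $O(X^{-1/6+\ve})$ on this circle. Its contribution to the residue is therefore $O(X^{11/6+\ve})$.

As $6\mathcal H(0)=9/(2L(2,\chi_4))$, Theorem \ref{t2} follows on adding \eqref{R2} and \eqref{R0}.

\section{Sums of dilates}

Sections 5--7 do not use Sections 3 and 4, and some letters are given new meanings. For $A\subseteq\Z$ we write $nA=A+\dots+A$ ($n$ summands) and $t\cdot A=\{ta:a\in A\}$. The additive energy of $A$ is the number of solutions of $a_1-a_2=a_3-a_4$ in $A$.

We use two standard results from \cite[Chapter 2]{TV}. Ruzsa's covering lemma says that $A$ is covered by at most $|A+G|/|G|$ translates of $G-G$. The Balog--Szemer\'edi--Gowers theorem says that if $B$ has additive energy at least $|B|^3/K$, with $K\ge2$, then some $A\subseteq B$ has $|A|\ge K^{-O(1)}|B|$ and $|A+A|\le K^{O(1)}|A|$.

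The following is the main theorem of Raghavan \cite{R}, in the case of the group $\Z$.

\begin{lemma}\label{rag}
Let $A\subseteq\Z$ be finite and non-empty, with $|A+A|\le K|A|$. Then there is $D\ll_\ve(\log2K)^{1+\ve}$ such that $A$ is covered by at most $e^D$ translates of a set $G=\varphi(Q\cap\Z^d)$ with $|G|\le e^D|A|$. Here $d\le D$, the set $Q\subseteq\mathbb R^d$ is a convex body symmetric about $0$, and $\varphi:\Z^d\to\Z$ is a homomorphism.
\end{lemma}

Such a set $G$ has the following property:
\begin{equation}\label{grow}
\begin{gathered}
0\in G=-G,\ \text{ and for all $n\ge1$ the set $nG$}\\
\text{is covered by at most $(2n+1)^D$ translates of $G$.}
\end{gathered}
\end{equation}
Indeed, take a maximal set of points $z_i\in nQ\cap\Z^d$ for which the bodies $z_i+\frac12Q$ are disjoint. Comparison of volumes shows that there are at most $(2n+1)^d$ of them. By maximality, the sets $z_i+(Q\cap\Z^d)$ cover $nQ\cap\Z^d$.

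The next lemma passes from control of each dilate $t\cdot G$ separately to control of all of them together. It is modelled on Flanders' theorem on spaces of matrices of bounded rank \cite{F}. The iteration follows the argument for small fields of Haramaty and Shpilka \cite{HS}; see also \cite[Section 6.2]{BC}.

\begin{lemma}\label{fl}
Let $D$ be large and let $T\ge2$ be an integer. Suppose that the finite set $G\subseteq\Z$ satisfies \eqref{grow}, and that $t\cdot G$ is covered by at most $e^D$ translates of $G$ for every integer $|t|\le D^4T$. Then there is a set $U\subseteq\Z$ with the following properties.

{\rm(i)} $G$ can be partitioned into $e^{O(D\log D)}$ classes $C$ with $C-C\subseteq U$.

{\rm(ii)} For all integers $n,J\ge1$,
$$\big|\{t_1u_1+\dots+t_nu_n:\ u_i\in U,\ t_i\in\Z,\ 0\le t_i<T^J\}\big|\le e^{O(JD\log^2(nD))}|G|.$$
\end{lemma}

\begin{proof}
For a finite set $A$ and a symmetric set $W\ni0$, let $N(t;A,W)$ be the largest size of a set $Y\subseteq A$ with $t(y-y')\notin W$ for all distinct $y,y'\in Y$. By maximality, $A$ can be split into $N(t;A,W)$ classes so that $t(a-a')\in2W$ whenever $a,a'$ lie in the same class.

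Put $m=\lceil5\log D\rceil$, so that $2^m\le D^4$. Let $G_j=3^jG$ and $\alpha_0=1$. We shall choose integers $\alpha_1,\dots,\alpha_m$ with $|\alpha_i|\le2^{m-i}T$. Once $\alpha_0,\dots,\alpha_i$ are chosen, define
\begin{gather*}
U_i=\{u\in\Z:\ \alpha_ju\in G_{m+1-i}\text{ for }0\le j\le i\},\\
W_i=\sum_{j=0}^i\alpha_j\cdot G_{m+1+2i},\qquad
N_i=\max_{|t|\le2^{m-i}T}N(t;U_i,W_i).
\end{gather*}
Since $2G\subseteq W_0$, the covering hypotheses give $\log N_0\ll Dm$.

Suppose that $i<m$, and let
$$U'=\{u\in\Z:\ \alpha_ju\in G_{m-i}\text{ for }0\le j\le i\}.$$
Among the integers of modulus at most $2^{m-i-1}T$, choose $\alpha=\alpha_{i+1}$ to maximize $M=N(\alpha;U',8W_i)$. From the definitions,
\begin{equation}\label{incl}
3U'\subseteq U_i,\quad U_{i+1}\subseteq U',\quad \alpha\cdot U_{i+1}\subseteq W_i,\quad 8W_i+\alpha\cdot(2U')\subseteq W_{i+1}.
\end{equation}
In particular $N_{i+1}\le M$. We claim that
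\begin{equation}\label{key}
MN_{i+1}^2\le N_i^2.
\end{equation}

Let $Z\subseteq U'$ be a set attaining $M$. Let the integer $\beta$ and the set $Y\subseteq U_{i+1}$ attain $N_{i+1}$. Split $U_i$ into at most $N_i$ classes for $t=\alpha+\beta$, and again for $t=\beta$. To $(z,y_1,y_2)\in Z\times Y^2$ assign the class of $z+y_1+y_2$ in the first splitting and the class of $z+y_2$ in the second. Suppose that two triples receive the same pair of classes, and let $(\dot z,\dot y_1,\dot y_2)$ be their difference. Then
$$(\alpha+\beta)(\dot z+\dot y_1+\dot y_2)\in2W_i,\qquad\beta(\dot z+\dot y_2)\in2W_i.$$
Subtracting, and using $\alpha(\dot y_1+\dot y_2)\in4W_i$, we get $\alpha\dot z+\beta\dot y_1\in8W_i$. By \eqref{incl} we have $\beta\dot y_1\in W_{i+1}$, so $\dot y_1=0$. Then $\alpha\dot z\in8W_i$, so $\dot z=0$. Finally $\beta\dot y_2\in2W_i\subseteq W_{i+1}$, so $\dot y_2=0$. The assignment is thus injective, which proves \eqref{key}.

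It follows that $N_{i+1}^3\le N_i^2$. Hence $\log N_m\ll(2/3)^mDm\le m/D$, and so $N_m=1$. Put $U=U_m$. Since $0\in U$, we have shown that
\begin{equation}\label{all}
t\cdot U\subseteq W_m\qquad(|t|\le T).
\end{equation}

For (i), cover each $\alpha_j\cdot G$ $(1\le j\le m)$ by at most $e^D$ translates of $G$. Classify $g\in G$ by choosing, for each $j$, a translate which contains $\alpha_jg$. There are at most $e^{mD}$ classes. If $g,g'$ are in the same class, then $\alpha_j(g-g')\in2G\subseteq G_1$ for $0\le j\le m$, so $g-g'\in U$.

For (ii), expand the $t_i$ in base $T$. By \eqref{all}, the set in question lies in $\sum_{0\le j<J}T^j\cdot(nW_m)$. By the hypotheses, $nW_m$ is covered by $e^{O(mD(m+\log n))}$ translates of $G$. Also $G+T\cdot G$ is covered by at most $(5e)^D$ translates of $G$. By induction on $J$, the set $\sum_{0\le j<J}T^j\cdot G$ is then covered by at most $(5e)^{JD}$ translates of $G$. These bounds give (ii).
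\end{proof}

\section{A trilinear exponential sum}

Let $\mathcal P_i$ be the set of primes in $(P_i,2P_i]$. The variables $p,q,l$ run over $\mathcal P_1,\mathcal P_2,\mathcal P_3$ respectively, and $\E$ denotes an average.

\begin{lemma}\label{tri}
Fix $0<\delta<1/20$. Let $y$ be sufficiently large, put $L=\log y$, and suppose that $L^{3/5+\delta}\le\log P_i\le L^{3/4}$ for $i=1,2,3$. Then, for all complex $\alpha_p,\beta_q,\gamma_l$ of modulus at most $1$,
$$\Big|\E_{p,q,l}\,\alpha_p\beta_q\gamma_l\,e\Big(\frac y{pql}\Big)\Big|\le\exp(-L^\delta).$$
\end{lemma}

\begin{proof}
Suppose that the inequality fails. Put
$$k=\Big\lfloor\frac L{2\log2P_1}\Big\rfloor,\quad h=2\Big\lfloor\frac L{4\log2P_2}\Big\rfloor,\quad
\rho=\exp(-hL^\delta),\quad R=L^{4/5-\delta}.$$
Then $L^{1/4}\ll h,k\le L^{2/5-\delta}$, and
$$\rho^{-1}=P_i^{o(1)},\qquad \rho^{-k}\le e^R,\qquad P_i\le e^R.$$
Both $(2P_1)^k$ and $(2P_2)^h$ are at most $y^{1/2}$. By the prime number theorem,
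\begin{equation}\label{size}
|\mathcal P_1|^k/k!\ge y^{1/2}e^{-O(R)},\qquad|\mathcal P_2|^h/h!\ge y^{1/2}e^{-O(R)}.
\end{equation}
We use repeatedly that distinct fractions with denominators at most $y^{1/2}$ differ by at least $1/y$.

\smallskip
\emph{Step 1: large values.} Let $f(\xi)=\E_p\,e(\xi/p)$. For an integer $m\ge1$ put
$$\Gamma_m=\{n\in\Z:\ |n|\le my,\ |f(n/m)|\ge\rho^2/64\}.$$
The sums $1/p_1+\dots+1/p_k$ lie in $(0,\frac12)$, and their distinct values are $1/y$-spaced. As $k<P_1$, each value arises from at most $k!$ tuples. The large sieve inequality gives
$$\sum_{|n|\le my}|f(n/m)|^{2k}\ll my\,k!\,|\mathcal P_1|^{-k}.$$
Hence, by \eqref{size},
\begin{equation}\label{Gam}
|\Gamma_m|\le m\,y^{1/2}e^{O(R)}.
\end{equation}

\smallskip
\emph{Step 2: additive energy.} For $\bq\in\mathcal P_2^h$ let
$$s(\bq)=\sum_{i=1}^h\frac{(-1)^i}{q_i},\qquad b(\bq)=\lfloor y\,s(\bq)\rfloor.$$
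Since $h$ is even, H\"older's inequality gives
$$\rho\le\E_{p,l}\big|\E_q\,\beta_qe(y/pql)\big|^h\le\E_{\bq}\E_l\,|f(ys(\bq)/l)|.$$
Replacing $ys(\bq)$ by $b(\bq)$ changes the right side by $O(1/P_1)=o(\rho)$. The proportion of tuples with a repeated entry is also $o(\rho)$. So a proportion at least $\rho/2$ of all tuples have distinct entries and satisfy
\begin{equation}\label{good}
\E_l\,|f(b(\bq)/l)|\ge\rho/4.
\end{equation}
Call these tuples good, and let $B$ be the set of their values $b(\bq)$. Each element of $B$ comes from at most $h!$ good tuples. Therefore
$$y^{1/2}e^{-O(R)}\le|B|\le y^{1/2}.$$

Let $B'$ be \emph{any} non-empty subset of $B$. By \eqref{good}, there are $c(b,l)$ of modulus $1$ with $\E_p\E_l\E_{b\in B'}\,c(b,l)e(b/lp)\ge\rho/4$. Cauchy's inequality in $p$ yields
$$\E_{l,l'}\,\E_{b,b'\in B'}\Big|f\Big(\frac{l'b-lb'}{ll'}\Big)\Big|\ge\frac{\rho^2}{16}.$$
For a proportion at least $\rho^2/32$ of the pairs $(l,l')\in\mathcal P_3^2$, the inner average is at least $\rho^2/32$. For each such pair, at least $\rho^2|B'|^2/64$ pairs $(b,b')$ satisfy $l'b-lb'\in\Gamma_{ll'}$. By Cauchy's inequality and \eqref{Gam}, each such pair $(l,l')$ has
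\begin{equation}\label{en}
\#\{b_1,\dots,b_4\in B':\ l'(b_1-b_2)=l(b_3-b_4)\}\ge e^{-O(R)}y^{-1/2}|B'|^4.
\end{equation}

\smallskip
\emph{Step 3: dilates.} By Cauchy's inequality, the left side of \eqref{en} is at most the additive energy of $B'$. Taking $B'=B$, we see that $B$ has additive energy at least $e^{-O(R)}|B|^3$. Put
$$D=L^{4/5-\delta/2}.$$
Apply the Balog--Szemer\'edi--Gowers theorem, and then Lemma \ref{rag} with $\ve=\delta/2$. We obtain a set $G$ satisfying \eqref{grow}, and a set $B_1\subseteq B$ contained in a translate of $G$, such that
$$y^{1/2}e^{-O(D)}\le|B_1|\le|G|\le y^{1/2}e^D.$$

Now use \eqref{en} a second time, with $B'=B_1$. Let $I=l\cdot(2G)\cap l'\cdot(2G)$. The left side of \eqref{en} is at most $|B_1|^2|I|$, so $|I|\ge e^{-O(D)}|G|$. Every element of $l\cdot G+l'\cdot G$ has at least $|I|$ representations as $lg+l'g'$ with $g,g'\in3G$. Hence
$$|l\cdot G+l'\cdot G|\le|3G|^2/|I|\le e^{O(D)}|G|,$$
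and $l\cdot G$ is covered by $e^{O(D)}$ translates of $l'\cdot(2G)$. We may fix $l'$ so that this holds for all $l$ in a set $\mathcal L\subseteq\mathcal P_3$ with $|\mathcal L|\ge\rho^2|\mathcal P_3|/32\ge P_3^{3/4}$.

Let $1\le t\le P_3^{1/3}$ be an integer. For $l_1,l_2\in\mathcal L$, the number $l_1+tl_2$ takes at most $4P_3^{4/3}<|\mathcal L|^2$ values. So $l_1-l_3=t(l_4-l_2)$ for some $l_1,\dots,l_4\in\mathcal L$ with $l_2\ne l_4$. Dilating by $l_4-l_2$, we find
$$|G+t\cdot G|\le|l_1\cdot G+l_2\cdot G+l_3\cdot G+l_4\cdot G|\le e^{O(D)}|8G|\le e^{O(D)}|G|.$$
By Ruzsa's lemma and \eqref{grow}, $t\cdot G$ is covered by $e^{O(D)}$ translates of $G$.

Lemma \ref{fl} therefore applies, with a constant multiple of $D$ in place of $D$ and with $T=\lfloor\exp(L^{3/5})\rfloor$. Let $U$ be the set which it provides, and put $\Delta=L^{4/5-\delta/3}$. By part (i), there is $B_2\subseteq B_1$ with
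$$B_2-B_2\subseteq U,\qquad|B_2|\ge e^{-\Delta}(2P_2)^h.$$

\smallskip
\emph{Step 4: counting fractions.} Put
$$J=\lfloor L^{1/5}\rfloor,\qquad n=\lfloor J/5\rfloor,\qquad g=\lfloor h/n\rfloor.$$
Then $gn\sim h$ and $g\log P_2\sim\frac52L^{4/5}$. At least $|B_2|$ good tuples have $b(\bq)\in B_2$. By fixing the last $h-g$ coordinates suitably, we retain at least $e^{-\Delta}(2P_2)^g$ of them. Let $w\ge0$ be the largest integer such that, by fixing $w$ further coordinates, we can retain a family $\mathcal C$ with
$$|\mathcal C|\ge e^{-\Delta}(2P_2)^gP_2^{-w/2}.$$
Since $|\mathcal C|\le(2P_2)^{g-w}$, we have $P_2^{w/2}\le e^\Delta$. Consequently
\begin{equation}\label{Cn}
|\mathcal C|^n\ge y^{1/2+o(1)},\qquad P_2^{g-w}>T^J.
\end{equation}
By the maximality of $w$, none of the $g-w$ free coordinates takes a given value on more than $P_2^{-1/2}|\mathcal C|$ members of $\mathcal C$. As $h^2P_2^{-1/2}=o(1)$, at least half of the $(\bq_1,\dots,\bq_n)\in\mathcal C^n$ have all their $n(g-w)\le h$ free entries distinct.

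Let $s'(\bq)$ be the part of the sum $s(\bq)$ which comes from the free coordinates. We count in two ways the numbers
$$z=t_1s'(\bq_1)+\dots+t_ns'(\bq_n),$$
where $(\bq_1,\dots,\bq_n)\in\mathcal C^n$ has distinct free entries, and each $t_i$ is an integer in $[1,T^J)$ with no prime factor in $\mathcal P_2$. Since $\sum_q1/q=o(1)$, there are at least $T^J/2$ choices for each $t_i$.

The reduced denominator of $z$ is the product of the free entries, and is at most $y^{1/2}$. So $z$ determines $(\bq_1,\dots,\bq_n)$ up to $h!$ possibilities. Given these tuples, $z$ determines $t_i$ modulo each free entry of $\bq_i$, and hence determines $t_i$, by \eqref{Cn}. The number of distinct $z$ is therefore at least
\begin{equation}\label{low}
\frac{|\mathcal C|^n}{2\,h!}\Big(\frac{T^J}2\Big)^n\ge y^{1/2+1/5+o(1)},
\end{equation}
and the corresponding numbers $yz$ are $1$-spaced.

On the other hand, the members of $\mathcal C$ agree in their fixed coordinates, and $B_2-B_2\subseteq U$. So there is a single real number $c$ such that $ys'(\bq)\in c+U+[-1,1]$ for all $\bq\in\mathcal C$. Thus
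$$yz=c(t_1+\dots+t_n)+(t_1u_1+\dots+t_nu_n)+O(nT^J)$$
with $u_i\in U$. The first bracket takes at most $nT^J$ values, and the second is controlled by Lemma \ref{fl}(ii). The number of distinct $z$ is therefore
$$\ll(nT^J)^2e^{O(JD\log^2L)}|G|\le y^{1/2+o(1)},$$
because $JD\le L^{1-\delta/2}$. This contradicts \eqref{low}.
\end{proof}

\section{The Proof of Theorem \ref{t3}}

We may suppose that $x$ is large. Put $L=\log x$ and $H=L^2$. By \eqref{vdc} and partial summation, the terms with $n>x^{1/3}$ contribute $O(1)$. By \eqref{vaaler} and \eqref{vin}, each dyadic range inside $(\exp(L^{7/10}),x^{1/3}]$ contributes $O(L^{-2})$. (Any exponent above $2/3$ would serve in place of $7/10$. This gives the bound $L^{2/3+\ve}$ without Lemma \ref{rag}.) We may therefore assume that $N\le\exp(L^{7/10})$.

Fix $0<\delta<1/20$, and let $P_0$ be the least power of $2$ exceeding $\exp(L^{3/5+2\delta})$. By a box we mean a set
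$$\mathcal B=\{spql:\ p\in\mathcal P_1,\ q\in\mathcal P_2,\ l\in\mathcal P_3\},$$
where $P_0\le P_1<P_2<P_3$ are powers of $2$, and $s$ is a positive integer with no prime factor above $P_1$. Distinct boxes are disjoint, as $p,q,l$ are the three largest prime factors of $spql$.

Count prime factors with multiplicity. An integer which lies in no box either has at most two prime factors above $P_0$, or has two prime factors in the same interval $(2^j,2^{j+1}]$ with $2^j\ge P_0$. By the estimates of Mertens and Chebyshev, the sum of $1/n$ over such $n\le N$ is
$$\ll(\log P_0)\log^2L+L\sum_{2^j\ge P_0}j^{-2}\ll L^{3/5+3\delta}.$$
The boxes which meet both $[1,N]$ and $(N,\infty)$ lie in $(N/8,8N)$, and so contribute $O(1)$ in total.

Finally, let $\mathcal B\subseteq[1,N]$ be a box and let $1\le h\le H$. Then $y=hx/s$ has $\log y\sim L$, and the hypotheses of Lemma \ref{tri} hold. Taking $\alpha_p=\chi(p)P_1/p$, and similarly for $\beta_q$ and $\gamma_l$, we get
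$$\sum_{n\in\mathcal B}\frac{\chi(n)}ne\Big(\frac{hx}n\Big)\ll L^{-3}\sum_{n\in\mathcal B}\frac1n.$$
The same bound holds for $-h$, by conjugation, and with $\chi$ replaced by $1$. By \eqref{vaaler}, the box contributes $O(L^{-2}\sum_{n\in\mathcal B}1/n)$ to the sum in Theorem \ref{t3}. These contributions add up to $O(1)$. Since $\delta$ is arbitrarily small, the theorem follows.

\section{The Proof of Theorem \ref{t1}}

Let $X_0\le X\le2X_0$. By Lemma \ref{l21} with $\theta=2/3$, the terms with $r>X_0^{1/2}$ contribute $O(\log X)$ to the series in Theorem \ref{t2}. Hence
\begin{equation}\label{EF}
\frac{E(X)}{X^2}=-\frac9{2L(2,\chi_4)}F(X)+O(\log X_0),
\end{equation}
where
$$F(X)=\sum_{r\le X_0^{1/2}}\frac{\chi_4(u)}r\Big(\log\frac{X_0}r\Big)\psi\Big(\frac X{uv}\Big).$$
By \eqref{mob} with $z=1$ and Theorem \ref{t3},
$$\sum_{r\le Y}\frac{\chi_4(u)}r\psi\Big(\frac X{uv}\Big)\ll(\log X)^{3/5+\ve}\qquad(Y\le X).$$
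Partial summation now proves \eqref{upper}.

The function $\psi(X/k)\psi(X/k')$ has period $kk'$, and by Parseval's identity its mean is $(k,k')^2/(12kk')$. At most $\tau(k)$ integers $r$ have $uv=k$, and they all satisfy $r\ge k$. Therefore
$$\frac1{X_0}\int_{X_0}^{2X_0}F(X)^2\,dX\ll(\log X_0)^2\Big(\sum_{k,k'\ge1}\frac{\tau(k)\tau(k')(k,k')^2}{(kk')^2}+\sum_{r,r'\le X_0^{1/2}}\frac1{X_0}\Big).$$
The bracket is bounded, which proves \eqref{mean}.

For \eqref{omega} we average over an arithmetic progression, following Erd\H os and Shapiro \cite{ES}. Let $w$ be large, let $M$ be the product of the odd primes up to $w$, and take $X_0=M^2$. Fix $a\in\{1,3\}$ and put $X_j=M(j+a/4)$ for $M\le j<2M$. We use the identities $\sum_{j\bmod m}\psi((j+t)/m)=\psi(t)$ and, for odd $b$, $\psi(b/4)=-\chi_4(b)/4$. With $g=(k,M)$, they give
$$\frac1M\sum_j\psi\Big(\frac{X_j}k\Big)=\frac gk\psi\Big(\frac{aM}{4g}\Big)+O\Big(\frac kM\Big)
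=-\frac{\chi_4(aM)\chi_4(g)g}{4k}+O\Big(\frac kM\Big).$$
It follows that
$$\frac1M\sum_jF(X_j)=-\frac{\chi_4(aM)}4\sum_{r\le M}c(r)\log\frac{X_0}r+O(\log X_0),$$
where
$$c(r)=\frac{\chi_4(u)\chi_4(g)g}{u^2v^3},\qquad g=(uv,M).$$
The function $c$ is multiplicative, and
$$\sum_{i\ge0}c(p^i)=\begin{cases}1+\big(p^{-1}+\chi_4(p)p^{-2}\big)(1-p^{-3})^{-1},&p\mid M,\\
\big(1+\chi_4(p)p^{-2}\big)(1-p^{-3})^{-1},&p\nmid M.\end{cases}$$
Hence $\sum_rc(r)\asymp\log w$. In the same way $\sum_r|c(r)|r^{1/\log w}\ll\log w$, and so $\sum_r|c(r)|\log r\ll\log^2w$. Since $\log X_0\le2\log r$ for $r>M$, and $\log X_0\asymp w$, we obtain
$$\frac1M\sum_jF(X_j)=-\frac{\chi_4(aM)}4(\log X_0)\sum_{r\ge1}c(r)+O(\log X_0).$$
The main term has order $\log X_0\log\log X_0$, and it has opposite signs for $a=1$ and $a=3$. Together with \eqref{EF}, this proves \eqref{omega}, and Theorem \ref{t1} follows.

\begin{thebibliography}{99}

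\bibitem{BD} O. Bordell\`es and F. Daval, \emph{On a smoothed Walfisz divisor problem}, arXiv:2607.01956.

\bibitem{BG} J. Bourgain and M. Z. Garaev, \emph{Sumsets of reciprocals in prime fields and multilinear Kloosterman sums}, Izv. Math. 78 (2014); arXiv:1211.4184.

\bibitem{BGK} J. Bourgain, A. A. Glibichuk and S. V. Konyagin, \emph{Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. 73 (2006), 380--398.

\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. 14 (2004), 27--57.

\bibitem{BC} J. Bri\"et, M. Christandl, I. Leigh, A. Shpilka and J. Zuiddam, \emph{Discreteness of asymptotic tensor ranks}, arXiv:2306.01718.

\bibitem{CV} C. Calder\'on and M. J. de Velasco, \emph{On divisors of a quadratic form}, Bol. Soc. Brasil. Mat. 31 (2000), 81--91.

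\bibitem{ES} P. Erd\H os and H. N. Shapiro, \emph{On the changes of sign of a certain error function}, Canad. J. Math. 3 (1951), 375--385.

\bibitem{F} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. 37 (1962), 10--16.

\bibitem{Ga} N. Gafurov, \emph{On the number of divisors of a quadratic form}, Proc. Steklov Inst. Math. 200 (1993), 137--148.

\bibitem{GK} S. W. Graham and G. Kolesnik, \emph{Van der Corput's Method of Exponential Sums}, Cambridge Univ. Press, 1991.

\bibitem{GZ} R. Guo and W. Zhai, \emph{Some problems about the ternary quadratic form $m_1^2+m_2^2+m_3^2$}, Acta Arith. 156 (2012), 101--121.

\bibitem{HS} E. Haramaty and A. Shpilka, \emph{On the structure of cubic and quartic polynomials}, Proc. STOC 2010, 331--340.

\bibitem{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. 47 (1978), 149--170.

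\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{Ka} A. A. Karatsuba, \emph{Analogues of Kloosterman sums}, Izv. Math. 59 (1995), 971--981.

\bibitem{LZ} K. Lapkova and N. H. Zhou, \emph{On the average sum of the $k$-th divisor function over values of quadratic polynomials}, arXiv:1909.07723.

\bibitem{R} R. Raghavan, \emph{Improved bounds for the Freiman--Ruzsa theorem}, arXiv:2512.11217.

\bibitem{SZ} Q. Sun and D. Zhang, \emph{Sums of the triple divisor function over values of a ternary quadratic form}, arXiv:1510.06170.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge Univ. Press, 2006.

\bibitem{W} A. Walfisz, \emph{Weylsche Exponentialsummen in der neueren Zahlentheorie}, VEB Deutscher Verlag der Wissenschaften, Berlin, 1963.

\bibitem{Yu} G. Yu, \emph{On the number of divisors of the quadratic form $m^2+n^2$}, Canad. Math. Bull. 43 (2000), 239--256.

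\bibitem{Z} L. Zhao, \emph{The sum of divisors of a quadratic form}, Acta Arith. 163 (2014), 161--177; arXiv:1401.2310.

\end{thebibliography}

\end{document}
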